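# The Piatetski-Shapiro prime number theorem and Mauduit's conjecture for almost every exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for almost every $c>1$ the number of $n\le x$ with $\lfloor n^c\rfloor$ prime is asymptotic to $x/(c\log x)$. This was known for almost every $c<2$. We also obtain the expected asymptotic for primes $\lfloor p^c\rfloor$, prove Mauduit's conjecture on the sum of digits of $\lfloor n^c\rfloor$, and show that the Thue–Morse and Rudin–Shapiro sequences are normal along $\lfloor n^c\rfloor$. Each result holds for almost every exponent, with no upper bound on $c$.

## 1. Introduction

### Previous results

**Primes.** Let $\pi_c(x)=\#\{n\le x:\lfloor n^c\rfloor\text{ is prime}\}$. For non-integral $c>1$ one expects
$$\pi_c(x)\sim \frac{x}{c\log x}.\tag{1}$$
Piatetski-Shapiro [PS] proved this for $c<12/11$. The range was extended to $c<1.1611\ldots$ by Rivat and Sargos [RS] and to $c<1.1612\ldots$ by Guo, Guo and Lu [GGL1]. In 1975 Leitmann and Wolke [LW] proved (1) for almost every $c\in(1,2)$. Deshouillers [De] showed that $\pi_c(x)\to\infty$ for almost every $c>1$.

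One also expects
$$\#\{p\le x:\lfloor p^c\rfloor\text{ is prime}\}\sim \frac{x}{c\log^2x}.\tag{2}$$
Balog [Ba] proved this for $c<5/6$, and it is now known for $c<13/15$ [GGL2, LLZ]. For almost every $c>0$, the ratio of the two sides is known to have limit superior at least $1$ [Ba]; see [GGL2] for shifted primes. Related metric results are in [HR, Ha]. I know of no earlier proof that (1) or (2) holds for even one $c>2$.

**Digits.** Let $s_q$ be the sum of digits in base $q$. Mauduit [Ma, Conjecture 1] conjectured that $s_q(\lfloor n^c\rfloor)$ is equidistributed modulo every $m$, for almost every $c>1$. This was known for almost every $c\in(1,2)$ (see [Ma, Sp1]) and for every $c\in(1,7/5)$ [MR]. For $q=m=2$, Spiegelhofer proved equidistribution for every $c\in(1,2)$ [Sp1] and for $c=3$ [Sp2].

Let $\mathbf t(n)=(-1)^{s_2(n)}$ be the Thue–Morse sequence. The Rudin–Shapiro sequence $\mathbf r(n)$ is $-1$ raised to the number of occurrences of $11$ in the binary expansion of $n$. It is conjectured that $\mathbf t(\lfloor n^c\rfloor)$ is normal for non-integral $c>1$; see [Dr, Ko]. Müllner and Spiegelhofer [MS] proved this for $1<c<3/2$. Both sequences are normal along the squares [DMR, Mü].

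### New results

Implied constants in the theorems may depend on everything except $x$.

**Theorem A.**

(i) There is an absolute $a>0$ such that, for almost every $c>1$,
$$\pi_c(x)=\frac1c\int_2^x\frac{dt}{\log t}+O\big(xe^{-a\sqrt{\log x}}\big).$$
The exceptional $c$ in any bounded interval form a set of Hausdorff dimension less than $1$.

(ii) Let $k\ge1$. For almost every $(c_1,\dots,c_k)\in(0,\infty)^k$ and every $A>0$,
$$\#\{p\le x:\lfloor p^{c_1}\rfloor,\dots,\lfloor p^{c_k}\rfloor\text{ all prime}\}=\frac1{c_1\cdots c_k}\int_2^x\frac{dt}{\log^{k+1}t}+O\Big(\frac x{\log^Ax}\Big).$$
In particular, (2) holds for almost every $c>0$.

**Theorem B.** For almost every $c>1$ the following hold.

(i) For all integers $q\ge2$, $m\ge1$ and $b$, there is $\eta>0$ such that
$$\#\{n\le x:s_q(\lfloor n^c\rfloor)\equiv b \bmod m\}=x/m+O(x^{1-\eta}).$$
Thus Mauduit's conjecture is true.

(ii) The sequences $\mathbf t(\lfloor n^c\rfloor)$ and $\mathbf r(\lfloor n^c\rfloor)$ are normal. Each sign pattern of length $k$ starts at $2^{-k}x+O(x^{1-\eta})$ positions $n\le x$, where $\eta=\eta(c,k)>0$.

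**Convention.** We extend every function $f$ on $\mathbb Z_{\ge0}$ to $[0,\infty)$ by $f(x)=f(\lfloor x\rfloor)$.

Theorems A and B(i) follow from two general results. The first assumes nothing about the structure of $f$.

**Theorem C.** Let $f:\mathbb Z_{\ge0}\to\mathbb C$ satisfy $|f|\le1$.

(i) For almost every $c>1$,
$$\sum_{n\le x}f(n^c)=\int_1^xf(t^c)\,dt+O(x^{1-\delta}),\qquad \delta=\frac1{2(c+3)^2}.$$
The exceptional $c$ in any bounded interval form a set of Hausdorff dimension less than $1$.

(ii) For almost every $c>0$ and every $A>0$,
$$\sum_{n\le x}\Lambda(n)f(n^c)=\int_1^xf(t^c)\,dt+O(x\log^{-A}x).$$

In particular, any set of integers that has a natural density is visited with that frequency by $\lfloor n^c\rfloor$ and by $\lfloor p^c\rfloor$, for almost every $c>1$.

**Theorem D.** Let $(w_n)$ be any sequence with $|w_n|\le 1$. For almost every $c>0$ and every $A>0$,
$$\sum_{\substack{2\le n\le x\\ \lfloor n^c\rfloor\text{ prime}}}w_n=\frac1c\sum_{2\le n\le x}\frac{w_n}{\log n}+O(x\log^{-A}x).$$

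The proof of normality also gives an analogue of Chowla's conjecture for the Liouville function $\lambda$. Here we obtain convergence in mean square only.

**Theorem E.** For every finite nonempty $S\subset\mathbb Z_{\ge0}$ and every $C>1$,
$$\lim_{x\to\infty}\int_1^C\Big|\frac1x\sum_{n\le x}\prod_{j\in S}\lambda\big((n+j)^c\big)\Big|^2dc=0.$$

The null sets in Theorems C and D depend on $f$ and $(w_n)$. The method does not decide any prescribed exponent.

### The idea

Glasscock [Gl] solves $y=ax+b$ in the sequence $\lfloor n^c\rfloor$ by letting $c$ vary and substituting $\theta=a^{1/c}$. The main condition becomes linear in the new parameter. He then uses a second moment argument, with a van der Corput estimate for the remaining nonlinear phase.

Following him, we let $c$ vary and estimate a second moment. Our parameter is $u=\log c$. Since
$$\log\log(n^c)=u+\log\log n,$$
changing the exponent translates all terms of the sequence by the same amount. Hence $\sum_nf(n^c)$ is a convolution in $u$. Its multiplier $\sum_n(\log n)^{i\tau}$ does not involve $f$, and derivative tests estimate it for $\tau$ up to any fixed power of the length of the sum. This is why nothing changes at $c=2$.

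Using Plancherel's theorem in this way is analogous to the classical Mellin–Parseval treatment of almost all short intervals. Section 4 uses the Halász–Montgomery large values argument. Section 5 uses Bergelson's PET induction [Be] after Taylor expansion on short intervals, as in Frantzikinakis [Fr]. For $c<2$, a reduction to Gowers norms by averaging over a slope appears in [Sp1].

**Notation.** We write $e(x)=e^{2\pi ix}$ and $\widehat F(\tau)=\int F(v)e^{-i\tau v}dv$. The symbol $\mathbb E$ denotes an average, and $\mathbb E_{h\le L}$ is over $1\le h\le L$. The parameter $N$ is large, and $\mathcal L=\log N$.

## 2. Exponential sums

We use Heath-Brown's derivative estimate [HB, Theorem 1]. If $k\ge3$ and $|\varphi^{(k)}|\asymp\mu$ on an interval $I$ of length at most $M$, then
$$\sum_{m\in I}e(\varphi(m))\ll M^{1+\varepsilon}\Big(\mu^{\frac1{k(k-1)}}+M^{-\frac1{k(k-1)}}+(M^k\mu)^{-\frac2{k^2(k-1)}}\Big).\tag{3}$$
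For an integer $B\ge3$, put $\sigma_B=1/(B(B+1))$.

**Lemma 1.** Let $I\subset[M,2M]$ be an interval and $0<Y\le M^B$. Suppose that $\varphi$ is real and smooth on $I$, with $|\varphi^{(j)}|\asymp YM^{-j}$ for $1\le j\le B+1$. Then
$$\sum_{m\in I}e(\varphi(m))\ll M/Y+M^{1-\sigma_B+\varepsilon}.$$

*Proof.* If $Y/M$ is below a suitable constant, then $\varphi'$ is monotone and $Y/M\ll|\varphi'|\le1/2$. The Kusmin–Landau inequality [GK, Theorem 2.1] gives $O(M/Y)$.

Otherwise apply (3) with the least $k\ge3$ such that $Y\le M^{k-1}$. Then $k\le B+1$, and the first two terms in the bracket are $O(M^{-\sigma_B})$. If $k\ge4$, then $Y>M^{k-2}\ge M^{k/2}$, so the third term is $O(M^{-1/(k(k-1))})$. If $k=3$, it is $O(M^{-1/9})$, and $\sigma_B\le1/12$. ∎

For fixed $j\ge1$, uniformly in $v\ge0$, we have as $t\to\infty$
$$\frac{d^j}{dt^j}\log(\log t+v)\sim\frac{(-1)^{j-1}(j-1)!}{t^j(\log t+v)},\qquad 
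\frac{d^j}{dt^j}\frac1{\log t+v}\sim\frac{(-1)^{j}(j-1)!}{t^j(\log t+v)^2}.\tag{4}$$

**Lemma 2.** Fix an integer $B\ge3$ and $A>0$. Uniformly for $N\le y\le2N$ and $|\tau|\le N^B$,
$$I(\tau):=\int_N^y(\log t)^{i\tau}dt\ll\frac{N\mathcal L}{1+|\tau|},\tag{5}$$
$$\sum_{N<n\le y}(\log n)^{i\tau}=I(\tau)+O(N^{1-\sigma_B+\varepsilon}),\tag{6}$$
$$\sum_{N<n\le y}\Lambda(n)(\log n)^{i\tau}=I(\tau)+O(N\mathcal L^{-A}).\tag{7}$$

*Proof.* For (5), integrate by parts using $(1+i\tau)(\log t)^{i\tau}=t\frac d{dt}(\log t)^{1+i\tau}$.

For (6), let $\varphi(t)=\frac\tau{2\pi}\log\log t$. If $|\tau|\le N$, then $\varphi'$ is monotone and $|\varphi'|\le1/2$, so the sum and the integral differ by $O(1)$ [Ti, Lemma 4.8]. If $|\tau|>N$, use (5) and Lemma 1 with $Y=|\tau|/\mathcal L$.

If $|\tau|\le\mathcal L^{2A+10}$, then (7) follows by partial summation from the prime number theorem with the classical error term. Suppose $|\tau|>\mathcal L^{2A+10}$. By (5), it suffices to bound the sum by $O(N\mathcal L^{-A})$.

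Apply Vaughan's identity [IK, §13.4] with both parameters $N^{1/3}$. It bounds the sum by a constant times
$$S_1=\mathcal L\sum_{\ell\le N^{2/3}}\ \max_{I\subset[N/\ell,2N/\ell]}\Big|\sum_{m\in I}(\log \ell m)^{i\tau}\Big|,$$
where $I$ runs over intervals, plus $O(\mathcal L)$ terms of the form
$$S_2=\Big|\sum_{M<m\le2M}\ \sum_{\substack{K<\ell\le2K\\N<\ell m\le y}}a_mb_\ell(\log\ell m)^{i\tau}\Big|.$$
Here $M,K\ge N^{1/3}$, $MK\asymp N$, $b_\ell\ll\mathcal L$, and $|a_m|$ is at most the number of divisors of $m$.

We use Lemma 1 with $4B$ in place of $B$. Taking $Y=|\tau|/\mathcal L$ gives
$$S_1\ll N\mathcal L^3(|\tau|^{-1}+N^{-\eta})$$
for some small $\eta=\eta(B)>0$. By Cauchy–Schwarz,
$$S_2^2\ll M\mathcal L^5\sum_{K<\ell,\ell'\le2K}\Big|\sum_{m\in I(\ell,\ell')}e\Big(\frac\tau{2\pi}\int_{\log\ell'}^{\log\ell}\frac{dv}{\log m+v}\Big)\Big|$$
for certain intervals $I(\ell,\ell')\subset[M,2M]$. When $\ell\ne\ell'$, (4) shows that Lemma 1 applies with $Y=|\tau||\ell-\ell'|/(K\mathcal L^2)$. Therefore
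$$S_2^2\ll N^2\mathcal L^5\big(K^{-1}+\mathcal L^3|\tau|^{-1}+N^{-\eta}\big).$$
The whole sum is $\ll N\mathcal L^5(|\tau|^{-1/2}+N^{-\eta/2})\ll N\mathcal L^{-A}$. ∎

## 3. The exponent as a translation parameter

**Lemma 3.** Fix an integer $C\ge2$ and put $T=N^{C+1}$. Suppose $|f(m)|\le M_0$ for $m\le(2N)^C$. Define $F(v)=f(\exp e^v)$ when $N^{1/C}\le\exp e^v\le(2N)^C$, and $F(v)=0$ otherwise. Let $\nu$ be a complex measure on $[N,2N]$ of total variation $O(N)$, and put
$$\widetilde\nu(\tau)=\int(\log t)^{i\tau}d\nu(t).$$
Then $\int|\widehat F|^2\ll M_0^2$ and
$$\int_{1/C}^C\Big|\int f(t^c)\,d\nu(t)\Big|^2dc\ll\int_{-T}^T|\widehat F(\tau)|^2|\widetilde\nu(\tau)|^2d\tau+M_0^2N.$$

*Proof.* The support of $F$ has length $O(1)$, so the first claim follows from Plancherel's theorem. For $c=e^u\in[1/C,C]$,
$$\int f(t^c)\,d\nu(t)=\int F(u+\log\log t)\,d\nu(t).$$
As a function of $u\in\mathbb R$, the right side has Fourier transform $\widehat F\,\widetilde\nu$. Also $dc\asymp du$. By Plancherel's theorem, it remains to bound the contribution of $|\tau|>T$.

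The step function $F$ has $O(N^C)$ jumps, so
$$\frac1{2\pi}\int|e^{ih\tau}-1|^2|\widehat F(\tau)|^2d\tau=\int|F(v+h)-F(v)|^2dv\ll M_0^2N^C|h|.$$
For $|\tau|>T$, the mean of $|e^{ih\tau}-1|^2$ over $0\le h\le2/T$ is at least $1$. Hence $\int_{|\tau|>T}|\widehat F|^2\ll M_0^2/N$. Since $\widetilde\nu\ll N$, the lemma follows. ∎

The next lemma is the usual passage from second moments to almost everywhere bounds.

**Lemma 4.** Let $J$ be a bounded interval. Let $D(x,c)$ be measurable in $c\in J$, with $D(y,c)-D(x,c)\ll(y-x+1)\log y$ for $2\le x\le y$. Suppose that for $N=2^j$ and $N\le y\le2N$,
$$\int_J|D(y,c)-D(N,c)|^2dc\ll N^2\epsilon(N).$$

(a) If $\epsilon(N)=N^{-\eta}$ with $0<\eta\le1$, then $D(x,c)\ll_c x^{1-\eta/5}$ for almost every $c\in J$.

(b) If one may take $\epsilon(N)=\mathcal L^{-A}$ for every $A$, then for almost every $c\in J$ we have $D(x,c)\ll_{c,A}x\log^{-A}x$ for every $A$.

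*Proof.* For an integer $1\le R\le N$, put
$$D_N^*(c)=\max_{1\le i\le R}|D(N+iN/R,c)-D(N,c)|.$$
By Chebyshev's inequality and the union bound,
$$\operatorname{meas}\{c\in J:D_N^*(c)>N/R\}\ll R^3\epsilon(N).\tag{8}$$
Outside this set, $D(y,c)-D(N,c)\ll N\mathcal L/R$ for all $y\in[N,2N]$.

Take $R=\lceil N^{\eta/4}\rceil$ in (a). Take $R=\lceil\mathcal L^{A+1}\rceil$ and $\epsilon(N)=\mathcal L^{-3A-5}$ in (b), with $A$ an integer. In both cases (8) is summable over $N=2^j$. Apply the Borel–Cantelli lemma and add the dyadic ranges. ∎

**Proof of Theorem C.** For (ii), let $\nu=\sum_{N<n\le y}\Lambda(n)\delta_n-1_{(N,y]}\,dt$. By (7), $\widetilde\nu(\tau)\ll N\mathcal L^{-A}$ for $|\tau|\le T$ and every $A$. Lemmas 3 and 4(b) give the result on $[1/C,C]$, and $C$ is arbitrary.

For (i), fix an integer $C\ge2$. Put $J=(C-1,C]$, $\sigma=\sigma_{C+1}$ and
$$D(x,c)=\sum_{n\le x}f(n^c)-\int_1^xf(t^c)\,dt.$$
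Take $\nu=\sum_{N<n\le y}\delta_n-1_{(N,y]}\,dt$. By (6) and Lemma 3, the hypothesis of Lemma 4 holds with $\epsilon(N)=N^{-7\sigma/4}$. With $R=\lceil N^{\sigma/2}\rceil$, the set in (8) has measure $O(N^{-\sigma/4})$.

Partition $J$ into $O(N^{C+1})$ intervals of length at most $1/N$, on each of which every $\lfloor n^c\rfloor$ with $n\le2N$ is constant. The function
$$c\mapsto\int_N^yf(t^c)\,dt=\frac1c\int_{N^c}^{y^c}f(v)v^{1/c-1}dv$$
has Lipschitz constant $O(N\mathcal L)$. So $D_N^*$ varies by $O(\mathcal L)$ on each interval of the partition.

Let $E_N=\{c\in J:D_N^*(c)>2N/R\}$. For large $N$, the intervals $I$ that meet $E_N$ lie inside the set in (8). For $0<\alpha<1$, Hölder's inequality shows that they satisfy
$$\sum_I|I|^\alpha\ll N^{(C+1)(1-\alpha)-\alpha\sigma/4}.$$
Choose $\alpha<1$ so that the exponent is negative. Summing over $N=2^j$ shows that $\limsup_jE_{2^j}$ has Hausdorff dimension at most $\alpha$.

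Let $c$ lie outside this set. Since $|f|\le1$, we have $D(y,c)-D(N,c)\ll N/R$ for all large $N=2^j$ and all $y\in[N,2N]$. Hence $D(x,c)\ll x^{1-\sigma/2}$. Finally, $\sigma>(c+3)^{-2}$ on $J$. ∎

**Proof of Theorems A(i) and B(i).** We apply Theorem C(i) and integrate by parts in
$$\int_1^xf(t^c)\,dt=\frac1c\int_1^{x^c}f(v)v^{1/c-1}dv.\tag{9}$$

If $f$ is the indicator of the primes, then $\int_0^Xf=\int_2^X dv/\log v+O(Xe^{-a\sqrt{\log X}})$. So (9) equals $c^{-1}\int_2^xdt/\log t+O(xe^{-a\sqrt{\log x}})$. This proves A(i).

Now let $f(n)=e(js_q(n)/m)$ with $m\nmid j$. Choose $\theta\in(0,1)$ with $|\sum_{0\le d<q}e(jd/m)|\le q^\theta$. The sum of $f$ over any interval $[hq^\ell,(h+1)q^\ell)$ has modulus at most $q^{\theta\ell}$. Therefore $\int_0^Xf\ll X^\theta$, and (9) is $O(x^{1-\eta})$ for some $\eta>0$. There are countably many triples $(q,m,j)$, so B(i) follows by orthogonality of characters modulo $m$. ∎

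## 4. Primes with arbitrary weights

**Proof of Theorem D.** Put $g(m)=\log m-1$ if $m$ is prime and $g(m)=-1$ otherwise. Let $F$ be the function attached to $g$ in Lemma 3, so $M_0\ll\mathcal L$. We first show that for every $A$,
$$\sup_\tau|\widehat F(\tau)|\ll\mathcal L^{-A}.\tag{10}$$
We have
$$\widehat F(\tau)=\sum_{N^{1/C}<m\le(2N)^C}g(m)\int_m^{m+1}(\log x)^{-1-i\tau}\frac{dx}x+O(N^{-1/C}).$$
Split the sum into $O(\mathcal L)$ ranges $X<m\le X'\le2X$. In each range $\log X\asymp\mathcal L$.

If $|\tau|\ge X\mathcal L^{A+2}$, each integral has modulus at most $2/|\tau|$, so the range contributes $O(\mathcal L^{-A-1})$.

Otherwise write the integral as $(\log m)^{-i\tau}V(m)$, where
$$V(t)=\int_0^1\Big(\frac{\log(t+v)}{\log t}\Big)^{-i\tau}\frac{dv}{(t+v)\log(t+v)}.$$
On $[X,2X]$ we have $V\ll X^{-1}$ and $V'\ll X^{-2}(1+|\tau|/X)\ll X^{-2}\mathcal L^{A+2}$. Subtract (6) from (7) at scale $X$ and discard the higher prime powers. This shows that the partial sums of $g(m)(\log m)^{-i\tau}$ over the range are $O(X\mathcal L^{-A'})$ for every $A'$. Partial summation proves (10).

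Now fix $A$ and $y\in[N,2N]$, and put
$$W(\tau)=\sum_{N<n\le y}w_n(\log n)^{i\tau},\qquad E=\{\tau\in[-T,T]:|W(\tau)|\ge N\mathcal L^{-A}\}.$$
On $E$, let $\chi=\overline W/|W|$. By Cauchy–Schwarz, followed by (5) and (6) with $B=C+2$,
$$\begin{aligned}(N\mathcal L^{-A}|E|)^2&\ll N\sum_{N<n\le2N}\Big|\int_E\chi(\tau)(\log n)^{i\tau}d\tau\Big|^2\\
&\ll N\int_E\int_E\Big(\frac{N\mathcal L}{1+|\tau-\tau'|}+N^{1-\eta}\Big)d\tau\,d\tau'\\
&\ll N^2\mathcal L^2|E|+N^{2-\eta}|E|^2\end{aligned}$$
for some $\eta>0$. For large $N$ the last term can be absorbed on the left, so $|E|\ll\mathcal L^{2A+2}$.

Lemma 3, together with (10) for a larger exponent, now gives
$$\int_{1/C}^C\Big|\sum_{N<n\le y}w_ng(n^c)\Big|^2dc\ll N^2\mathcal L^{2-2A}+N^2|E|\sup|\widehat F|^2+N\mathcal L^2\ll N^2\mathcal L^{2-2A}.$$
By Lemma 4(b), for almost every $c>0$ we have $\sum_{n\le x}w_ng(n^c)\ll x\log^{-A}x$ for every $A$.

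For $n\ge2$ we have $\log\lfloor n^c\rfloor=c\log n+O(n^{-c})$. So the indicator that $\lfloor n^c\rfloor$ is prime equals
$$\frac{1+g(n^c)+O(n^{-c})}{c\log n}.$$
Partial summation finishes the proof. ∎

**Proof of Theorem A(ii).** We induct on $k$. The case $k=0$ is the prime number theorem. Fix $(c_1,\dots,c_{k-1})$ for which the formula holds. Let $w_n$ be the indicator that $n,\lfloor n^{c_1}\rfloor,\dots,\lfloor n^{c_{k-1}}\rfloor$ are all prime. Theorem D and partial summation give the formula for almost every $c_k$. The set of $k$-tuples for which it holds is Borel, so Fubini's theorem applies. ∎

## 5. Correlations and normality

For $s\ge2$ and finitely supported $g:\mathbb Z\to\mathbb R$, the Gowers norm is defined by
$$\|g\|_{U^s(\mathbb Z)}^{2^s}=\sum_{n\in\mathbb Z,\ h\in\mathbb Z^s}\ \prod_{\omega\in\{0,1\}^s}g(n+\omega\cdot h).$$
It is a translation invariant norm. For an integer $H\ge1$, put
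$$\|f\|_{s;x,H}=H^{-(s+1)/2^s}\,\|f1_{(x,x+H]}\|_{U^s(\mathbb Z)}.$$
Up to constants depending on $s$, this is the usual normalised Gowers norm on the interval.

**Proposition 5.** Fix an integer $d\ge1$, a number $\rho\in(0,1/2)$ and a finite nonempty $S\subset\mathbb Z_{\ge0}$. Put $K=3^{d+3}$. There are $s\ge2$ and $\kappa>0$ with the following property.

Let $f:\mathbb Z_{\ge0}\to[-1,1]$, $|w_n|\le1$ and $c_0\in[d+\rho,d+1-\rho]$. For a large integer $N$, put
$$X=N^{c_0},\qquad H=\lfloor N^\rho\rfloor,\qquad \epsilon_0=N^{-\rho}+\frac1X\int_X^{KX}\|f\|_{s;x,H}\,dx.$$
Then
$$\mathcal L\int_{c_0}^{c_0+1/\mathcal L}\Big|\mathbb E_{N<n\le2N}\,w_n\prod_{j\in S}f\big((n+j)^c\big)\Big|^2dc\ll_{d,\rho,S}\epsilon_0^{\kappa}.\tag{11}$$

### 5.1 A differencing lemma

Let $\Omega$ be a bounded interval and let $F:\mathbb R\to[-1,1]$ be measurable and supported in $\Omega$. Write $\langle G,G'\rangle=|\Omega|^{-1}\int_{\mathbb R}G\overline{G'}$, with associated norm $\|\cdot\|$. For a tuple $\mathbf q=(q_1,\dots,q_r)$ of positive integers, not necessarily distinct, put
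$$\Gamma_{\mathbf q}(\beta)=\frac1{|\Omega|}\int F(z)\prod_{i=1}^rF(z+q_i\beta)\,dz.$$

**Lemma 6.** There are $R\in\mathbb N$ and $\kappa_1\in(0,1]$, depending only on $d$ and $S$, with the following property. Let $P$ be a real polynomial of degree $d$, and let $\beta=P^{(d)}$. For every integer $L\ge2$ and all $|w_h|\le1$,
$$\Big\|\mathbb E_{h\le L}\,w_h\prod_{j\in S}F(\cdot+P(h+j))\Big\|\ll_{d,S}\Big(\frac1L+\max_{\mathbf q}|\Gamma_{\mathbf q}(\beta)|\Big)^{\kappa_1}.$$
The maximum is over $1\le r\le R$ and $1\le q_i\le L^R$.

The point is that only the leading coefficient of $P$ appears on the right.

*Proof.* We may assume that $L$ is large.

Call any translate of a function $F(z)\prod_{i=1}^rF(z+q_i\beta)$, with $r\ge0$ and positive integers $q_i$, a *block*. Blocks have norm at most $1$. If $G$ is a block and $q$ is a nonzero integer, then $G(z)G(z+q\beta)$ is a block, because its least integer offset occurs exactly once.

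Let $\Delta p(h)=p(h+1)-p(h)$, and let $\mathcal M$ be the $\mathbb Z$-span of $P,\Delta P,\dots,\Delta^dP=\beta$. The identity $p(h+k)=\sum_i\binom ki\Delta^ip(h)$ shows that $\mathcal M$ is closed under shifts by positive integers. If $p\in\mathcal M$ has degree one, then
$$p(h+k)-p(h)=km\beta,\tag{12}$$
where $m\neq0$ is the integer coefficient of $\Delta^{d-1}P$ in $p$.

A *system* is a nonempty list $(G_i,p_i)_{i=1}^\ell$ of blocks $G_i$ and polynomials $p_i\in\mathcal M$, such that every $p_i$ and every $p_i-p_j$ with $i\ne j$ is nonconstant. Put
$$v_h=\prod_iG_i(\cdot+p_i(h)),\qquad \mathcal N=\sup_{|w_h|\le1}\|\mathbb E_{h\le L}w_hv_h\|.$$
If $d\ge2$, we start from the system $(F,P(\cdot+j))_{j\in S}$. If $d=1$, we start from the single pair $(\prod_{j\in S}F(\cdot+j\beta),P)$.

*One step.* Expanding the square gives
$$\mathcal N^2\le L^{-1}+2\,\mathbb E_{k\le L}\mathbb E_{h\le L}|\langle v_h,v_{h+k}\rangle|.$$
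For $i\ne j$, the polynomial $p_i(h+k)-p_j(h)$ is constant in $h$ for at most one $k$. Indeed, it is never constant if $p_i$ is linear, and two such values of $k$ would force $p_i$ to be linear. Discarding these values, we find $k\le L$ for which none of these differences is constant and
$$\mathcal N^2\ll \ell^2/L+\mathbb E_{h\le L}|\langle v_h,v_{h+k}\rangle|.\tag{13}$$

Among the $2\ell$ polynomials $p_i(h),p_i(h+k)$, the only pairs with constant difference are $p_i(h),p_i(h+k)$ with $p_i$ linear. By (12), we can merge the two factors of each such pair into one block attached to $p_i$.

Relabel so that $p_1$ has least degree, and substitute $z\mapsto z-p_1(h)$. This gives
$$\langle v_h,v_{h+k}\rangle=\langle G,v'_h\rangle,$$
where $G$ is a block independent of $h$. There are two cases.

* If $\ell=1$ and $p_1$ is linear, then $v_h'=1$. The average in (13) equals $|\Gamma_{\mathbf q}(\beta)|$ for some nonempty $\mathbf q$, and we stop.
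* Otherwise $v'_h$ comes from a new system with fewer than $2\ell$ members. Choosing signs and applying Cauchy–Schwarz bounds the average in (13) by the quantity $\mathcal N'$ of the new system.

*Termination.* The *type* of a system is $(n_d,\dots,n_1)$, where $n_j$ is the number of distinct leading coefficients among its polynomials of degree $j$. A step preserves $n_j$ for $j>\deg p_1$ and lowers $n_{\deg p_1}$ by one. So the type decreases in the lexicographic order, which is a well-ordering.

From a given type and size, only finitely many types and sizes can be reached in one step. Induction on the type therefore bounds the number of steps in terms of the initial type and size, and hence in terms of $d$ and $S$.

Each step multiplies the largest integer coordinate of the polynomials in $\mathcal M$ by $O(L^d)$. It also at most doubles the number of factors in a block. By (12), the final $\mathbf q$ has $O(1)$ entries, each at most $L^{O(1)}$. Combining the inequalities (13) proves the lemma. ∎

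### 5.2 Proof of Proposition 5

Take $R$ and $\kappa_1$ from Lemma 6, and let $s=R+1$. Put
$$L=\lfloor\epsilon_0^{-\kappa_0}\rfloor,\qquad Q=L^R,$$
where $\kappa_0>0$ is sufficiently small in terms of $d$ and $R$. We may assume that $\epsilon_0$ is small, since otherwise (11) is trivial. Then $2\le L\le N^{\kappa_0\rho}$ and $Q^2\le N^{\rho/2}$.

**Step 1: change of parameter.** Put
$$Z=X\log X,\qquad\Phi(z)=\exp e^{z/Z},\qquad a(t)=Z\log\log t.$$
Let $\Omega=\Phi^{-1}([X,KX])$ and $F=(f\circ\Phi)1_\Omega$. Wherever $\Phi\asymp X$, we have $\Phi'\asymp1$ and $\Phi''\ll1/X$. In particular $|\Omega|\asymp X$. Since $F$ has $O(X)$ jumps,
$$\frac1{|\Omega|}\int|F(z+u)-F(z)|\,dz\ll|u|.\tag{14}$$

Let $z=Z\log c$, with $c$ in the range of (11). For $t\in[N,3N]$ we have $t^c=\Phi(z+a(t))\in[X,KX]$. Also $dz\asymp X\mathcal L\,dc$. So the left side of (11) is
$$\ll\Big\|\mathbb E_{N<n\le2N}\,w_n\prod_{j\in S}F(\cdot+a(n+j))\Big\|^2.\tag{15}$$

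**Step 2: Taylor expansion.** Replace $n$ by $n+h$ and average over $h\le L$. This changes the function in (15) by $O(L/N)$ in norm.

By (4), $|a^{(i)}(t)|\asymp XN^{-i}$ on $[N,3N]$ for each fixed $i\ge1$. Let $P_n$ be the Taylor polynomial of degree $d$ of $h\mapsto a(n+h)$, and let $\beta_n=a^{(d)}(n)$. For $h\le L$ and $j\in S$,
$$a(n+h+j)-P_n(h+j)\ll L^{d+1}XN^{-d-1}\le L^{d+1}N^{-\rho}.$$
Apply (14), then Lemma 6 for each $n$, and then Jensen's inequality. Since the norms involved are at most $1$, this shows that (15) is
$$\ll L^{d+1}N^{-\rho}+\Big(\frac1L+\sum_{\mathbf q}\mathbb E_n|\Gamma_{\mathbf q}(\beta_n)|\Big)^{\kappa_1}.\tag{16}$$

There are $O(Q^R)$ tuples $\mathbf q$. We shall prove that each satisfies
$$\mathbb E_n|\Gamma_{\mathbf q}(\beta_n)|\ll Q^2\epsilon_0.\tag{17}$$
Then (16) is $\ll L^{d+1}\epsilon_0+(L^{-1}+L^{R(R+2)}\epsilon_0)^{\kappa_1}$, which gives (11) for small $\kappa_0$.

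**Step 3: averaging over the leading coefficient.** Let $D=XN^{-d}$. Then
$$H\le D\le N^{1-\rho},\qquad D^2/X=D/N^d\le N^{-\rho}.$$
The numbers $\beta_n$ are monotone, of size $O(D)$, with consecutive gaps $\asymp D/N$. By (14), $\Gamma_{\mathbf q}$ has Lipschitz constant $O(Q)$. Hence
$$\mathbb E_n|\Gamma_{\mathbf q}(\beta_n)|\ll QN^{-\rho}+\frac1D\int_{|\beta|\ll D}|\Gamma_{\mathbf q}(\beta)|\,d\beta.\tag{18}$$

**Step 4: return to the original variable.** Let $|\beta|\ll D$ and $z\in\Omega$. Put $x=\Phi(z)$ and $\xi(x)=\Phi'(z)=x\log x/Z$. Then $\xi\asymp1$, $\xi'\ll1/X$, and
$$\Phi(z+q_i\beta)=x+q_i\beta\xi(x)+O(Q^2N^{-\rho}).$$

Perturbing an argument of $f$ by $O(\eta)$ changes the value only if that argument is within $O(\eta)$ of an integer. The map $x\mapsto x+q_i\beta\xi(x)$ has derivative $\asymp1$. So this happens on a subset of $[X,KX]$ of measure $O(\eta X)$. Removing the cutoffs $1_\Omega(z+q_i\beta)$ changes $\Gamma_{\mathbf q}$ by $O(QD/X)$. Therefore
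$$\Gamma_{\mathbf q}(\beta)=\frac1{|\Omega|}\int_X^{KX}f(x)\prod_{i=1}^rf\big(x+q_i\beta\xi(x)\big)\frac{dx}{\xi(x)}+O(Q^2N^{-\rho}).$$

Replace $x$ by $x+m$ and average over integers $1\le m\le H$. The endpoints move by $O(H)$ and $1/\xi$ changes by $O(H/X)$. The quantity $q_i\beta\xi$ changes by $O(QDH/X)=O(QN^{-\rho})$. The same perturbation argument gives
$$|\Gamma_{\mathbf q}(\beta)|\ll\frac1X\int_X^{KX}|\Psi(x,\beta\xi(x))|\,dx+Q^2N^{-\rho},$$
where
$$\Psi(x,b)=\mathbb E_{m\le H}f(x+m)\prod_{i=1}^rf(x+m+q_ib).$$

Insert this in (18) and, for fixed $x$, substitute $b=\beta\xi(x)$. Since $H\le D$, we may also shift $b$ by any $l\le H$ after enlarging its range by a constant factor. Thus
$$\mathbb E_n|\Gamma_{\mathbf q}(\beta_n)|\ll Q^2N^{-\rho}+\frac1{XD}\int_X^{KX}\int_{|b|\ll D}\mathbb E_{l\le H}|\Psi(x,b+l)|\,db\,dx.\tag{19}$$

**Step 5: Gowers norms.** Fix $x$ and $b$, and choose a prime $p\in(4QH,8QH]$. Identify $\mathbb F_p$ with $\{1,\dots,p\}$. Define
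$$g_0(m)=f(x+m)1_{m\le H},\qquad g_i(m)=f(x+q_ib+m)\quad(1\le i\le r),$$
and $g_{r+1}(l)=1_{l\le H}\operatorname{sgn}\Psi(x,b+l)$. Then
$$\mathbb E_{l\le H}|\Psi(x,b+l)|=\frac{p^2}{H^2}\,\mathbb E_{m,l\in\mathbb F_p}\,g_0(m)\,g_{r+1}(l)\prod_{i=1}^rg_i(m+q_il).$$

We use the standard generalised von Neumann argument. For $1\le i\le r+1$, the linear form inside $g_i$ vanishes on some $\mathbf v_i\in\mathbb F_p^2$ with first coordinate $1$. For $i\le r$ this uses $q_i\not\equiv0\pmod p$.

Translate $(m,l)$ by $\sum_it_i\mathbf v_i$ and average over $t_1,\dots,t_{r+1}\in\mathbb F_p$. The factor $g_i$ is bounded by $1$ and is independent of $t_i$, while $g_0$ becomes $g_0(m+\sum_i t_i)$. Applying Cauchy–Schwarz once in each $t_i$ bounds the average over $\mathbb F_p^2$ by
$$\|g_0\|_{U^{r+1}(\mathbb F_p)}\le\|g_0\|_{U^s(\mathbb F_p)}\le\|f\|_{s;x,H}.$$
Here the norms on $\mathbb F_p$ are the usual averaged ones, which increase with the order. The last inequality holds because $p>2H$, so every cube modulo $p$ with vertices in $\{1,\dots,H\}$ is a cube in $\mathbb Z$.

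Hence $\mathbb E_{l\le H}|\Psi(x,b+l)|\ll Q^2\|f\|_{s;x,H}$. With (19), this proves (17) and the proposition. ∎

### 5.3 Proof of Theorem B(ii)

Let $f=\mathbf t$ or $\mathbf r$. Konieczny [Ko, Theorems A and B] proved that every normalised Gowers norm of $f$ on $[0,M)$ is bounded by a constant times a negative power of $M$. So for each $s\ge2$ there is $\theta\in(0,(s+1)/2^s)$ with
$$\|f1_{[0,2^\ell)}\|_{U^s(\mathbb Z)}\ll2^{\theta\ell}.$$

For $0\le n<2^\ell$ we have $f(h2^\ell+n)=\pm f(n)$. For fixed $h$, the sign is constant on each half of the range of $n$. By the triangle inequality, the same bound therefore holds on every interval $[h2^\ell,(h+1)2^\ell)$.

Any interval of $H$ nonnegative integers is a disjoint union of such intervals, with at most two of each length. Hence $\|f\|_{s;x,H}\ll H^{\theta-(s+1)/2^s}$, uniformly in $x\ge0$.

Thus $\epsilon_0$ in Proposition 5 is bounded by a negative power of $N$, uniformly in $c_0$. Take $w_n=1_{n\le y}$ and cover $[d+\rho,d+1-\rho]$ by $O(\mathcal L)$ intervals of length $1/\mathcal L$. For some $\eta\in(0,1]$ we obtain
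$$\int_{d+\rho}^{d+1-\rho}\Big|\sum_{N<n\le y}\prod_{j\in S}f\big((n+j)^c\big)\Big|^2dc\ll N^{2-\eta}\qquad(N\le y\le2N).\tag{20}$$

Apply Lemma 4(a) for all $d$, all $S$ and all rational $\rho$. For almost every $c>1$, every sum $\sum_{n\le x}\prod_{j\in S}f((n+j)^c)$ with $S\neq\emptyset$ then has a power saving. The indicator that the pattern $(e_0,\dots,e_{k-1})\in\{\pm1\}^k$ starts at $n$ is
$$2^{-k}\prod_{j=0}^{k-1}\big(1+e_jf((n+j)^c)\big).$$
Expanding this product and summing over $n\le x$ finishes the proof. ∎

### 5.4 Proof of Theorem E

Matomäki, Radziwiłł, Tao, Teräväinen and Ziegler [MRTTZ] proved that, for fixed $s$ and $\theta>0$,
$$\int_X^{2X}\|\lambda\|_{s;x,H}\,dx=o(X)\qquad(X^\theta\le H\le X).$$
So for $f=\lambda$ we have $\epsilon_0=o(1)$ in Proposition 5, uniformly in $c_0$. Hence the left side of (20) is $o(N^2)$, uniformly in $y$.

Adding dyadic ranges with Minkowski's inequality proves the claim on each interval $[d+\rho,d+1-\rho]$. The remaining $c\in[1,C]$ contribute $O_C(\rho)$. Let $\rho\to0$. ∎
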